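\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,mathpazo,hyperref}
\usepackage[utf8]{inputenc}
\usepackage[capitalize,nameinlink,noabbrev]{cleveref}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{question*}{Question}

\newcommand{\Z}{\mathbb Z}
\newcommand{\FF}{\mathbb F_2}
\newcommand{\calB}{\mathcal B}
\newcommand{\calM}{\mathcal M}
\newcommand{\calO}{\mathcal O}
\newcommand{\calS}{\mathcal S}

\title{Free-by-cyclic groups act freely on\\ CAT(0) cube complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every mapping torus of an automorphism of a finitely generated free group acts freely on a CAT(0) cube complex. This answers a question of Hagen and Wise. The proof includes (i) an elementary construction of walls cutting periodic elements, and (ii) a virtual extension theorem for homomorphisms from peripheral suspensions to perfect groups.
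\end{abstract}

\section{Introduction}

The purpose of this note is to establish the following statement.

\begin{thm*}[\cref{thm;main}]
Every free-by-cyclic group acts freely on a CAT(0) cube complex.
\end{thm*}

Here a \emph{free-by-cyclic} group is a semidirect product $F\rtimes_\phi\Z$ with $F$ free of finite rank; nothing is assumed about $\phi$. We reserve the word \emph{cubulable} for groups with a proper and cocompact action on a CAT(0) cube complex. The complex in the theorem cannot always be finite dimensional. Indeed, Gersten's free-by-cyclic group contains commuting elements $a\neq1$ and $t$ such that $t$, $at$ and $a^2t$ are conjugate \cite{Gersten}. This forces $a$ to fix a point in any semisimple action on a complete CAT(0) space, and cubical actions in finite dimension are semisimple.

Several cases were known. Hagen and Wise cubulated the hyperbolic free-by-cyclic groups \cite{HW15,HW16}, and their work raises the question of free actions in general. Wise found a free action for Gersten's group \cite{WiseTub}, and Button did so for all tubular free-by-cyclic groups \cite{Button}. Hagen and Wise treated polynomially growing automorphisms under additional hypotheses \cite{HWpoly}. To our knowledge the question was open even for linear growth.

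Dahmani, Krishna and Mutanguha cubulated all hyperbolic hyperbolic-by-cyclic groups, by an induction over invariant free factor systems \cite{DKM}. We follow their induction, and we apply their theorem to Dehn fillings. Their inductive step promotes the relative cubulation of \cite{DK} to a cubulation, using that the ambient group is hyperbolic and the peripheral subgroups are cubulable. Neither holds for us, and three constructions take the place of this step. In \cref{sec;tilt} we tilt the fibre so that it cuts a given periodic element. In \cref{sec;tubes} we cut the remaining elements of a polynomially growing mapping torus, by walls that avoid prescribed curves. In \cref{sec;infinity} we extend actions from a peripheral suspension to the whole group. This last step rests on the fact that a suitable Dehn filling has one-dimensional boundary.

Linton showed that a finitely generated extension of $\Z$ by a free group of any rank embeds in a free-by-cyclic group in our sense \cite{Linton}. Inducing actions, we obtain:

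\begin{cor*}
If a finitely generated group has a finite index subgroup $F\rtimes\Z$, with $F$ free of arbitrary rank, then it acts on a CAT(0) cube complex with finite stabilisers.
\end{cor*}

Our argument shows that every nontrivial element has positive translation length. It does not show that the displacement of a vertex is a proper function on the group, so we leave a question.

\begin{question*}
Does every free-by-cyclic group have a metrically proper action on a CAT(0) cube complex?
\end{question*}

\section{Wall structures}\label{sec;walls}

For a countable set $\Omega$, let $\FF[\Omega]$ be the group of finite subsets under symmetric difference. It is the vertex set of a CAT(0) cube complex, the \emph{cube} on $\Omega$, on which $\calS(\Omega)=\FF[\Omega]\rtimes\mathrm{Sym}(\Omega)$ acts. A \emph{wall structure} on a countable group $\Gamma$ is a homomorphism $\Gamma\to\calS(\Omega)$, that is, an action on $\Omega$ together with a cocycle $b\colon\Gamma\to\FF[\Omega]$. This language is a variant of that of \cite{Cornulier}. Put
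\[\tau(\gamma)=\lim_{n\to\infty}|b(\gamma^n)|/n.\]
The function $\tau$ is homogeneous, invariant under conjugation, and subadditive on commuting elements. It is unchanged when we add a coboundary to $b$, which amounts to moving the base vertex. An element is \emph{cut} if $\tau(\gamma)>0$; it then fixes no point of the cube. A subgroup is \emph{bounded} if $|b|$ is bounded on it.

Wall structures have two sources. An action on a CAT(0) cube complex gives one, where $b(\gamma)$ is the set of hyperplanes separating a base vertex from its $\gamma$-translate. Next, let $A$ be a subset of a finitely generated group $\Gamma$. An edge of the Cayley graph is a \emph{boundary edge} of $A$ if it has exactly one endpoint in $A$. If these edges form finitely many orbits under the stabiliser of $A$, then we may take for $b(\gamma)$ the set of translates of $A$ containing exactly one of $1$ and $\gamma$.

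Finitely many wall structures can be added by disjoint union. A wall structure on a finite index subgroup $\Gamma_0$ \emph{induces} one on $\Gamma$, through the action on a product of $[\Gamma:\Gamma_0]$ cubes. It cuts every element that has a power cut in $\Gamma_0$. A subgroup is bounded in it if all its conjugates meet $\Gamma_0$ in bounded subgroups.

For $\gamma$ of infinite order, call an infinite $\langle\gamma\rangle$-orbit in $\Omega$ \emph{crossing} if it meets $b(\gamma)$ in an odd number of points. Coboundaries do not affect this notion, and the crossing orbits of $y\gamma y^{-1}$ are the $y$-translates of those of $\gamma$.

\begin{lem}\label{lem;crossing}
After adding a coboundary, $b(\gamma)$ consists of one point in each crossing orbit and at most one point in each of finitely many finite orbits. Hence $\tau(\gamma)$ is the number of crossing orbits, and $\langle\gamma\rangle$ is bounded if there are none.
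\end{lem}
\begin{proof}
The sum of two points in the same orbit lies in $(1+\gamma)\FF[\Omega]$.
\end{proof}

In particular, for an action on a finite dimensional CAT(0) cube complex, every element is either cut or fixes a point.

The \emph{subdivision} of a wall structure is the set $\Omega\times\FF$, on which $\gamma$ sends $(\omega,i)$ to $(\gamma\omega,i+1)$ if $\gamma\omega\in b(\gamma)$ and to $(\gamma\omega,i)$ otherwise, with the cocycle $\gamma\mapsto M+\gamma M$ for $M=\Omega\times\{0\}$. Subdividing doubles $|b|$. The new cocycle meets every finite $\langle\gamma\rangle$-orbit in an even number of points. Moreover, a bounded subgroup now fixes a vertex, since $M$ differs by a finite set from an invariant set \cite{BPP}.

\begin{lem}\label{lem;tree}
Let $\Gamma$ act on a tree $T$ with finite quotient and without inversions. Suppose each vertex group has a wall structure in which the incident edge groups are bounded. Then $\Gamma$ has a wall structure, with an equivariant map $\pi\colon\Omega\to T$, such that:
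\begin{enumerate}
\item $\Omega$ contains the set of edges of $T$, and $\pi$ sends an edge to its midpoint;
\item for each vertex $v$, after adding a coboundary, every $b(\gamma)$ projects into $[v,\gamma v]$ and contains the edges of this segment;
\item an element of a vertex group is cut if and only if it was cut before.
\end{enumerate}
\end{lem}
\begin{proof}
Subdivide. Replace each vertex of $T$ by the corresponding cube, and attach each edge equivariantly at vertices fixed by its stabiliser. The result is a CAT(0) cube complex mapping to $T$, and we take its hyperplanes.
\end{proof}

\begin{lem}\label{lem;cyclic}
Let $\Gamma=\Gamma_1*_{\langle c\rangle}\Gamma_2$ or $\Gamma_1*_{\langle c\rangle}$, with $c$ of infinite order. Suppose the vertex groups have wall structures that cut all nontrivial elements and give the same value of $\tau$ to the two images of $c$. Then $\Gamma$ has a wall structure that cuts all nontrivial elements.
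\end{lem}
\begin{proof}
Subdivide. For each image $c'\in\Gamma_i$ of $c$ and each $n\ge0$, add infinitely many copies of $\Gamma_i/\langle c'^n\rangle$ with the zero cocycle. Now both images of $c$ have infinitely many orbits of each size. By \cref{lem;crossing}, their cocycles are supported on equally many crossing orbits, with one point in each. Identifying the underlying sets with one set $\Omega$, the two images are therefore conjugate in $\calS(\Omega)$. So the homomorphisms from the vertex groups extend, up to conjugacy, to $\Gamma$. Add the wall structure of the Bass--Serre tree.
\end{proof}

\section{Ingredients}\label{sec;ingredients}

From now on $\Gamma=F\rtimes_\phi\langle t\rangle$, and $h\colon\Gamma\to\Z$ is the \emph{height}, with kernel $F$ and $h(t)=1$. A nontrivial element of $F$ is \emph{periodic} if it commutes with an element of nonzero height.

Conjugacy classes in $F$ grow polynomially or exponentially under $\phi$. Those of polynomial growth are the classes carried by a canonical finite malnormal family of finitely generated subgroups, the \emph{polynomial subgroups} \cite[Prop.~1.4]{Levitt}. If all classes grow polynomially, then so does the word length of each element \cite[Lem.~2.3]{Levitt}. In that case a power of $\phi$ is \emph{triangular} \cite{BFH}: it is represented by a map of a finite graph that fixes the vertices and sends the $i$-th edge $E_i$ to $E_iu_i$, where $u_i$ is a loop in the earlier edges. If instead some class grows exponentially, then $\Gamma$ is hyperbolic relative to the suspensions of the polynomial subgroups \cite{DL,Ghosh}.

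We use the terminology of \cite[Sec.~2--3]{DKM} for free factor systems. The \emph{Kurosh co-rank} of $\calB=(B_1,\dots,B_\ell)$ is $\ell+r$, where $F=B_1*\dots*B_\ell*F_r$. The next statement combines \cite[Thm.~1.1]{DK} and \cite[Thm.~0.1]{DL} with \cite[Sec.~3]{DKM}, where their hypothesis on twinned subgroups is removed.

\begin{thm}[cf.\ \cite{DK,DL,DKM}]\label{thm;relative}
Let $\calB$ be a maximal $\phi$-periodic proper free factor system, of Kurosh co-rank at least $3$, that carries every periodic element. Suppose $\phi$ preserves the conjugacy class of each $B_i$. Then $\Gamma$ is hyperbolic relative to the suspensions $P_i=B_i\rtimes\Z$. It acts cocompactly on a CAT(0) cube complex whose cell stabilisers are trivial or conjugate to finite index subgroups of the $P_i$. \qed
\end{thm}

\begin{thm}[cf.\ \cite{DKM}]\label{thm;DKM}
If a group $G$, possibly with torsion, and an extension $G\rtimes\Z$ are both hyperbolic, then $G\rtimes\Z$ is cubulable. \qed
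\end{thm}

Cubulable hyperbolic groups are virtually special \cite{Agol}. So their quasiconvex subgroups are separable, and they have finite index subgroups that embed in right-angled Coxeter groups, acting cocompactly on convex subcomplexes of the Davis complexes \cite{HagWise}.

\begin{thm}[cf.\ \cite{Osin,Sun,WiseBook,AGM}]\label{thm;filling}
Let $G$ be hyperbolic relative to $P_1,\dots,P_k$. Let $N_i\lhd P_i$, and let $K$ be their normal closure.
\begin{enumerate}
\item If the $N_i$ avoid a certain finite set of nontrivial elements, then the groups $P_i/N_i$ embed in $G/K$, which is hyperbolic relative to them. Moreover, $K$ is a free product of conjugates of the $N_i$, with one factor $\gamma N_i\gamma^{-1}$ for each coset $\gamma KP_i$.
\item Suppose $G$ is hyperbolic and cubulable. If the $N_i$ lie in certain finite index subgroups of the $P_i$, and each $P_i/N_i$ is virtually cyclic, then $G/K$ is hyperbolic and cubulable. \qed
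\end{enumerate}
\end{thm}

We call a filling \emph{deep} if it satisfies the conclusions of (1).

\begin{lem}\label{lem;special}
Suppose $\Gamma$ is hyperbolic relative to subgroups $P_i=H_i\rtimes\langle t_i\rangle$, where $H_i\le F$ is finitely generated, possibly trivial, and $h(t_i)\ne0$. For any set $J$ of indices, there is a deep filling $\Gamma/K$ that is hyperbolic and cubulable, and in which $P_i/N_i$ is finite for $i\in J$ and infinite virtually cyclic for $i\notin J$.
\end{lem}
\begin{proof}
The $\Gamma$-conjugates of the $H_i$ form finitely many conjugacy classes in $F$, and a malnormal family. So $F$ is hyperbolic relative to them. Fill along characteristic finite index subgroups $H_i'\le H_i$ that avoid a large finite set. By \cref{thm;filling}(1), applied to $F$ and to $\Gamma$, the quotient is $\bar F\rtimes\Z$, where $\bar F$ is hyperbolic relative to finite groups and $\bar F\rtimes\Z$ is hyperbolic relative to the virtually cyclic groups $P_i/H_i'$. Both groups are hyperbolic, so \cref{thm;DKM} applies. Now use \cref{thm;filling}(2), with finite index kernels for $i\in J$ and trivial kernels otherwise. The resulting $N_i\le P_i$ can be made to avoid any given finite set of nontrivial elements.
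\end{proof}

The last ingredient describes the bottom of the induction.

\begin{lem}\label{lem;JSJ}
Suppose no proper free factor system carries all the polynomial subgroups. After replacing $\phi$ by a power, $\Gamma$ is the fundamental group of a finite graph of groups with edge groups $\Z^2$ not contained in $F$. Each vertex group is a mapping torus $F_v\rtimes\Z$ with $F_v\le F$. Either its monodromy is triangular, or it is the fundamental group of a finite volume hyperbolic $3$-manifold in which the incident edge groups are parabolic.
\end{lem}
\begin{proof}
We may assume $F$ is not cyclic. It is freely indecomposable relative to the polynomial subgroups, so it has a $\phi$-invariant JSJ tree for cyclic splittings relative to them \cite[Thm.~9.18]{GL}. Thus $\Gamma$ acts on this tree. After passing to a power, edge stabilisers are $\Z^2$ and vertex stabilisers are $F_v\rtimes\Z$. Each $F_v$ is cyclic, rigid, or quadratically hanging.

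A rigid $F_v$ has no splitting over a trivial or cyclic group relative to a certain finite family of finitely generated subgroups, all of whose elements grow polynomially. Suppose its monodromy grows exponentially. Rescaled iterates of a Cayley tree then subconverge to a nontrivial very small $\mathbb R$-tree \cite{CL}. The scaling factors grow exponentially, so the subgroups in the family are elliptic in the limit. By \cite[Thm.~9.6]{BF}, $F_v$ splits over a trivial or cyclic group relative to them, a contradiction. So a power of the monodromy is triangular.

If $F_v$ is quadratically hanging, then polynomial subgroups meet it only in subgroups of boundary groups. Each boundary curve grows polynomially, for otherwise an essential arc ending on it would give a relative free splitting of $F$. Hence the monodromy preserves the peripheral structure and has no other periodic class. It is induced by a pseudo-Anosov homeomorphism, and the mapping torus is hyperbolic \cite{Thurston}.
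\end{proof}

\section{Tilting the fibre}\label{sec;tilt}

The walls of this section are relatives of the cut-and-cross-join surfaces of Cooper, Long and Reid \cite{CLR} and of Wise's walls in tubular groups \cite{WiseTub}. We close them up as in Stallings' proof of Marshall Hall's theorem.

\begin{prop}\label{prop;tilt}
Every periodic element $a\in F$ is cut by some wall structure on $\Gamma$.
\end{prop}
\begin{proof}
Passing to a finite index subgroup and conjugating, we may assume that $a$ commutes with $t$ and is cyclically reduced in a basis $S$ of $F$. We work in the Cayley graph for $S\cup\{t\}$. Call the cosets $\gamma\langle t\rangle$ \emph{lines} and the $S$-edges \emph{horizontal}. The horizontal edges at height $k$ form a tree $T_k$ that meets each line once.

An oriented edge $e$ of $T_k$ has height $h(e)=k$ and a label in $S^{\pm1}$. Its \emph{branch} $D_e$ is the union of the lines meeting the component of $T_k-e$ into which $e$ points. Thus $\Gamma=D_e\sqcup D_{\bar e}$. Put $U_k=\{h\ge k\}$.

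\smallskip\noindent\emph{Tiles.}
A \emph{tile} consists of a finite nonempty set of lines, a finite set of oriented horizontal edges called \emph{ports}, and a set $U\subseteq\Gamma$. We require that the lines and the branches of the ports partition $\Gamma$, and that $U$ agrees with $U_{h(e)}$ on $D_e$ for each port $e$. We use the translates of three tiles. The \emph{flat} tile has the line $\langle t\rangle$, the horizontal edges leaving $1$, and the set $U_0$.

Let $e_0$ be the edge leaving $1$ labelled by the first letter of $a$, and let $D=D_{e_0}$. Then $a^n\in D$ exactly when $n>0$. As $\phi$ is a quasi-isometry, only finitely many edges of $T_1$ have exactly one endpoint in $D$. Choose a finite subtree $Y_1\subset T_1$ containing these edges and $t$, and let $Y_0=e_0$. For $k=0,1$, the lines through $Y_k$ and the branches of the edges leaving $Y_k$ form a partition of $\Gamma$ refining $\{D,\Gamma-D\}$.

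The tile $P^+$ takes the lines and ports of $Y_1$ inside $D$, those of $Y_0$ outside $D$, and the set $U_0-(D\cap T_0)$. The tile $P^-$ takes the remaining lines and ports of $Y_0$ and $Y_1$, and the set $U_1\cup(D\cap T_0)$.

Two tiles are \emph{adjacent} if one has a port $e$ and the other has the port $\bar e$. The lines and the other branches of the second tile then partition $D_e$.

\smallskip\noindent\emph{Closing up.}
Let $e_+\subset T_1$ and $e_-\subset T_0$ be the ports of $P^+$ whose branches contain $a^n$ and $a^{-n}$, respectively, for all large $n$. Put $u=a^mt$ with $m$ large. The edge $ue_-$ lies in $T_1$ beyond $e_+$. It points towards $e_+$, because its branch contains the line $\langle t\rangle$. Placing flat tiles along the geodesic between these edges, we get a chain of adjacent tiles from $P^+$ to $uP^+$.

Form a finite graph $\Lambda$ whose vertices are $P^+$, these flat tiles, and $P^-$. First join the ports used by the chain, which gives a cycle through $P^+$. Among the edges leaving a finite subtree of $T_k$, the labels $s$ and $s^{-1}$ occur equally often. The same is therefore true of the unused ports of our tiles, and we join these in pairs with inverse labels.

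The group $\Gamma$ acts freely and transitively on the oriented edges with a given label. So we can assign a tile to each vertex of the universal cover $\tilde\Lambda$ of the component of $P^+$, in such a way that joined ports are opposite edges. The assignment is equivariant for a homomorphism from the deck group to $\Gamma$, whose image $H$ contains $u$.

\smallskip\noindent\emph{The wall.}
For a finite subtree $\Theta\subset\tilde\Lambda$, the lines of its tiles and the branches of its unjoined ports partition $\Gamma$. Let $A_\Theta$ agree with the set of each tile on the lines of that tile, and with $U_{h(e)}$ on the branch of each unjoined port $e$. Attaching a tile with set $U$ along $e$ changes $A_\Theta$ by $U\triangle U_{h(e)}\subseteq D_e$. This is empty for a flat tile. For $\gamma P^\pm$ it is one of the two halves of $\gamma T_0$ determined by $\gamma e_0$, and its height is within $1$ of $h(e)$.

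The ports pointing away from $P^+$ whose branches contain a given line lie along a path or ray of $\tilde\Lambda$, and these branches are strictly decreasing. In a tree, a strictly decreasing sequence of half-trees containing a given vertex is finite. So each height occurs finitely often among these ports. Consequently $A_\Theta$ converges pointwise, as $\Theta$ exhausts $\tilde\Lambda$, to an $H$-invariant set $A$.

Every horizontal boundary edge of $A$ is $\gamma e_0$ for a tile $\gamma P^\pm$ that occurs. A line of a tile contains exactly one boundary edge. Any other line lies in infinitely many nested branches. Their heights change by at most one at each step, so they tend to $+\infty$ or $-\infty$, and the line contains no boundary edge. Thus $A$ has finitely many $H$-orbits of boundary edges, and defines a wall structure.

Finally, $\langle t\rangle$ is a line of $P^+$, and $t^k\in A$ exactly when $k\ge0$. Since $a^{mj}=u^jt^{-j}$, we have $a^{mj}\in A$ exactly when $j\le0$. The translates $a^{mi}A$ for $0\le i<n$ are therefore distinct and separate $1$ from $a^{mn}$. So $a$ is cut.
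\end{proof}

\section{Tubes}\label{sec;tubes}

To pass from a vertex group to the whole group, we need walls that avoid the edge groups. We obtain them by joining walls in pairs along the curves to be avoided. This is an algebraic form of tubing in $3$-manifolds; compare the turns of Hsu and Wise \cite{HsuWise} and the use of cubical small cancellation in \cite{HWpoly}.

\begin{prop}\label{prop;tubes}
Let $\phi$ be triangular, and let $\calM\subset\Gamma-F$ be finite. There are a wall structure on $\Gamma$ and finitely many periodic elements such that no element of $\calM$ is cut, and every nontrivial element of $F$ is either cut or conjugate to a power of one of these periodic elements.
\end{prop}
\begin{proof}
We induct on the number of edges of the graph; if there are none, take $\Omega$ empty. The last edge gives an action of $\Gamma$ on a tree $T$, in which $F$ has trivial edge stabilisers. Edge stabilisers in $\Gamma$ are generated by elements of height one, and vertex stabilisers are mapping tori of triangular maps with fewer edges.

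Apply the induction hypothesis to the vertex groups, marking the generators of the incident edge groups and conjugates of the elliptic elements of $\calM$. Let $(\Omega,b,\pi)$ be given by \cref{lem;tree}. It remains to deal with the loxodromic elements of $\calM$. Call the translates of their axes \emph{marked}.

\smallskip\noindent\emph{Marked axes.}
If the axes of two elements share a segment much longer than their translation lengths, their commutator fixes an edge. It lies in $F$, so it is trivial, and the axes coincide. Hence there is $D$ such that distinct marked axes overlap in length at most $D$.

The stabiliser $\Gamma_A$ of a marked axis $A$ is abelian. Indeed, $\Gamma_A\cap F$ is torsion-free with trivial edge stabilisers, so it is trivial or generated by a translation $a$. As $\phi$ is unipotent on $H_1(F)$, it is unipotent on the torsion-free lower central quotients of $F$. So no element of $\Gamma$ conjugates $a$ to $a^{-1}$. Thus $\Gamma_A\cap F$ is central in $\Gamma_A$, with cyclic quotient. Note that $a$, if it exists, is periodic.

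Choose one element of $\calM$ for each orbit of marked axes, and let $g_A$ be its conjugate with axis $A$. This is well defined since $\Gamma_A$ is abelian. Let $\calO_A\subseteq\Omega$ be the union of the crossing orbits of $g_A$. Then $\calO_{\gamma A}=\gamma\calO_A$, and $\pi(\calO_A)\subseteq A$ by \cref{lem;tree}(2).

\smallskip\noindent\emph{The new structure.}
Fix $L$ such that every $g_A^L$ has translation length greater than $3D+4$. For each marked axis $A$ and each $\omega\in\calO_A$, join
\[(\omega,0)\quad\text{to}\quad(g_A^L\omega,1)\]
by a \emph{tube}, which we picture as the segment $[\pi(\omega),g_A^L\pi(\omega)]$ of $A$. Let $\Omega'$ be the quotient of $\Omega\times\{0,1\}$ by the equivalence relation that tubes generate. Let $b'$ be the image of the cocycle $b\times\{0,1\}$ under the linear map $\FF[\Omega\times\{0,1\}]\to\FF[\Omega']$.

Uncut elements remain uncut. The element $g=g_A$ has no finite orbit in $\Omega$, so up to a coboundary $b(g)=\sum\omega_j$ with $\omega_j\in\calO_A$. Then $b'(g)=(g^L+1)\sum[\omega_j,1]$ lies in $(g+1)\FF[\Omega']$, and $g$ is not cut. Any other element of $\Gamma_A$ has a power that is the product of a power of $g$ and an element of an edge group, and these commute. So no element of $\calM$ is cut by $b'$.

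A pair $(\omega,i)$ is an end of at most one tube along each marked axis. In a reduced chain of tubes, consecutive tubes therefore overlap in length at most $D$. Since $T$ is a tree, we deduce:
\begin{itemize}
\item[$(*)$] if $(\omega',i')\ne(\omega,i)$ are equivalent, then $[\pi(\omega),\pi(\omega')]$ begins with a subsegment, of length greater than $2D+4$, of some tube at $(\omega,i)$.
\end{itemize}
In particular, distinct pairs over one vertex $v$ remain distinct in $\Omega'$. By \cref{lem;tree}(2), an element that fixes $v$ and is cut by $b$ is also cut by $b'$.

\smallskip\noindent\emph{Loxodromic elements.}
Let $x$ be loxodromic, with an axis $B$ that is not marked. We find an edge $e\subset B$ and $i\in\{0,1\}$ such that every tube at $(e,i)$ leaves $B$ within distance $2D+4$.

If every marked axis meets $B$ in length at most $2D+4$, any choice works. Otherwise some marked axis $A$ meets $B$ in a longer segment or ray $I$, with an endpoint $p$. Take $e\subset I$ with midpoint at distance between $D+1$ and $D+2$ from $p$. Every other marked axis through $e$ leaves $A$, and hence $B$, within distance $D$. Choose $i$ so that the tube along $A$ at $(e,i)$ runs towards $p$.

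By $(*)$, no other pair over $B$ is equivalent to $(e,i)$. The same holds for its translates under $\langle x\rangle$. With a base vertex over $B$, the set $b(x^n)$ lies over $B$ and contains $n$ such translates of $e$. So $|b'(x^n)|\ge n$ and $x$ is cut.

The uncut nontrivial elements of $F$ are thus conjugate to powers of the periodic elements coming from the vertex groups, or of generators of the groups $\Gamma_A\cap F$. These fall into finitely many conjugacy classes.
\end{proof}

\section{Closing up at infinity}\label{sec;infinity}

For a hyperbolic group $Q$, write $\bar Q=Q\cup\partial Q$. The following lemma is an application of Scott's reflection trick \cite{Scott}, in the form given by Haglund \cite{Haglund}.

\begin{lem}\label{lem;half}
Let $Q$ be hyperbolic and cubulable, and let $S_0,S_1\subseteq\partial Q$ be disjoint closed sets. There is a set $A\subseteq Q$ that contains all points of $Q$ near $S_1$ and none near $S_0$, with the following property. Some quasiconvex subgroup $H$, whose limit set misses $S_0\cup S_1$, preserves $A$ and has finitely many orbits of boundary edges.
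\end{lem}
\begin{proof}
Let a finite index subgroup $Q_0$ lie in a right-angled Coxeter group and act cocompactly on a convex subcomplex $X$ of the Davis complex. Let $Y$ be the convex hull of a large ball in $X$. Let $L$ be the set of hyperplanes of the Davis complex dual to an edge with exactly one endpoint in $Y$. Each has a \emph{far side}, disjoint from $Y$.

The reflections in $L$ generate a right-angled Coxeter group $W$, two generators commuting exactly when the hyperplanes cross. The translates $wY$ partition the vertices of the Davis complex, and $wY$ is on the far side of $s\in L$ exactly when $w$ has a reduced expression beginning with $s$.

Fix disjoint closed neighbourhoods of $S_0$ and $S_1$ in $X\cup\partial X$. Let $L_0$ and $L_1$ consist of the hyperplanes whose far sides meet these respective neighbourhoods. If the ball is large, far sides meet $X$ in sets of small visual diameter. Then $L_0\cap L_1=\emptyset$. Also, no member of $L_0$ crosses a member of $L_1$, since they would cross in the convex set $X$. With $L_*=L-(L_0\cup L_1)$ and $W_*=\langle L_*\rangle$, we get
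\[W=\langle L_0\cup L_*\rangle*_{W_*}\langle L_1\cup L_*\rangle.\]

Let $A$ be the set of vertices of $X$ in those $wY$ for which the first letter of $w$ outside $L_*$ exists and belongs to $L_1$. This describes one side of the base edge in the Bass--Serre tree. So $A$ is invariant under $H=Q_0\cap W_*$, and each of its boundary edges has an endpoint in $X\cap W_*Y$. The latter set is convex and $H$-cocompact, and it misses the far sides of $L_0\cup L_1$. Every vertex of $X-Y$ near $S_i$ is on the far side of a member of $L_i$. Pull $A$ back by a $Q_0$-equivariant quasi-isometry $Q\to X$.
\end{proof}

A flat bundle over a circle extends over some surface when its holonomy is a product of commutators. We now apply this observation on the boundary of a Dehn filling.

\begin{thm}\label{thm;extension}
Under the hypotheses of \cref{thm;relative}, each $P_i$ has a finite index subgroup $N_i$ such that every homomorphism from $N_i$ to a perfect group extends to a finite index subgroup of $\Gamma$.
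\end{thm}
\begin{proof}
By \cref{lem;special}, there is a deep filling $Q=\Gamma/K$ along finite index subgroups $N_i\lhd P_i$ that is hyperbolic and cubulable. Let $\sigma\colon N_1\to R$ be a homomorphism to a perfect group.

\smallskip\noindent\emph{Step 1: $\dim\partial Q\le1$.}
Represent $\phi$ by a graph map with disjoint invariant subgraphs for the $B_i$. Its mapping torus is an aspherical $2$-complex, with disjoint aspherical subcomplexes for the $P_i$. In the cover with group $K$, the components of their preimages are classifying spaces for the free factors in \cref{thm;filling}(1). Collapsing each to a point gives a simply connected acyclic $2$-complex, on which $Q$ acts properly. So $Q$ has virtual cohomological dimension at most $2$, and the claim follows from \cite{BM}.

\smallskip\noindent\emph{Step 2: a labelling.}
Fix a finite presentation of $\Gamma$ and finite generating sets for the $N_i$, and let $d$ bound the lengths of all these relators and generators. Let $C$ be the Cayley graph of $Q$ for the generators of $\Gamma$. A \emph{labelling} assigns an element of $R$ to each oriented edge of $C$, with inverse elements on opposite edges. The \emph{holonomy} of a path is the product of its labels.

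By \cref{thm;filling}(1), there is a retraction $r\colon K\to N_1$ killing every $\gamma N_i\gamma^{-1}$ except those with $i=1$ and $\gamma\in KP_1$. Choose a labelling $z$ whose holonomy on loops at $1$ is $\sigma\circ r$. Loops reading relators of $\Gamma$ have trivial holonomy. So do all but finitely many loops reading generators of the $N_i$.

These two kinds of loops make $C$ simply connected. By hyperbolicity, they fill each geodesic triangle within a bounded distance of it. Hence geodesic triangles far from $1$ have trivial holonomy. It follows that each point of $\partial Q$ has an open neighbourhood $U\subset\bar Q$ and a function $\psi\colon U\cap Q\to R$ such that every geodesic or edge between $x,y\in U\cap Q$ has holonomy $\psi(x)^{-1}\psi(y)$.

By Step 1, we can cover $\partial Q$ by finitely many such pairs $(U_i,\psi_i)$, with no three $U_i$ meeting. On $U_i\cap U_j\cap Q$ the function $\psi_i\psi_j^{-1}$ is a constant $g_{ij}$.

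\smallskip\noindent\emph{Step 3: far from $1$, the labelling comes from walls.}
Statements in this step hold outside a finite subset of $Q$. Take a continuous partition of unity $(\lambda_i)$ subordinate to the $U_i$. The open sets $V_{ij}=\{\lambda_i>0,\lambda_j>0\}$, for $i<j$, are pairwise disjoint. For each nonempty one, write $g_{ij}$ as a product of commutators:
\[g_{ij}=\rho_1\rho_2\cdots\rho_{4m},\qquad \rho_{k+2}=\rho_k^{-1}\ \text{ for }k\equiv1,2\pmod4.\]
Choose disjoint closed intervals $I_1<\dots<I_{4m}$ in $(0,1)$. The $k$-th \emph{window} is the compact part of $V_{ij}$ where $\lambda_j\in I_k$.

For $k\equiv1,2$, apply \cref{lem;half} to obtain a set $A$ that contains the part of $V_{ij}$ between windows $k$ and $k+2$, and otherwise meets only these two windows. We arrange that its boundary edges, and the limit set of its subgroup, lie inside the two windows. Give $A$ the label $\rho_k$. Let $w$ be the labelling in which an edge entering one of these sets receives its label, an edge leaving it receives the inverse, and other edges receive $1$.

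For $x\in V_{ij}\cap Q$, let $n(x)$ be the number of windows that $x$ has passed as $\lambda_j$ increases. A point inside a window has passed it if it is on the same side of the corresponding set $A$ as the points just beyond that window. Put
\[\psi_i'(x)=\rho_1\cdots\rho_{n(x)},\qquad\psi_j'(x)=g_{ij}^{-1}\psi_i'(x),\]
and put $\psi_i'=1$ where $\lambda_i=1$. An edge from $x$ to $y$ in $\{\lambda_i>0\}$ has $w$-label $\psi_i'(x)^{-1}\psi_i'(y)$. The function $u=\psi_i^{-1}\psi_i'$ does not depend on $i$. Extend it to all of $Q$ with $u(1)=1$, and replace the $z$-label of each edge from $x$ to $y$ by its product with $u(x)^{-1}$ on the left and $u(y)$ on the right. This preserves the holonomy of loops at $1$. Now $z=w$ outside a finite set.

\smallskip\noindent\emph{Step 4: a finite cover.}
List the sets of Step 3 as $A_1,\dots,A_n$. Let $H_j$ be their subgroups, which have pairwise disjoint limit sets, and let $\Sigma_j$ be the set of endpoints of boundary edges of $A_j$. Choose a ball $B$ about $1$ such that $z=w$ on edges not contained in $B$, and such that $B$ contains every point within $d$ of two different $\Sigma_j$. Let $B^+$ be its $d$-neighbourhood.

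We claim there are finite index subgroups $H_j'\le H_j$, and a finite index subgroup $Q'\le Q$ containing them, such that for $\gamma\in Q'$:
\begin{enumerate}
\item[(a)] if $\gamma B^+$ meets $B^+$, then $\gamma=1$;
\item[(b)] if $\gamma B^+$ meets $\Sigma_j$, then $\gamma\in H_j'$;
\item[(c)] if $\gamma\Sigma_i$ comes within $d$ of $\Sigma_j$, then $\gamma\in H_j'H_i'$.
\end{enumerate}
This is the usual ping-pong argument \cite{Gitik}. Gromov products between elements of different $H_j$ are bounded. By residual finiteness, choose the $H_j'$ so that their nontrivial elements are very long. Reduced words in the $H_j'$ then give uniform quasigeodesics, so these subgroups generate a quasiconvex free product $H^*$.

In (c), the element $x\gamma y$ has bounded length for some $x\in H_j$ and $y\in H_i$. For $\gamma\in H^*$, this is impossible if a syllable of $\gamma$ remains after absorbing an initial $H_j'$-syllable and a final $H_i'$-syllable. This proves (c) in $H^*$; the same argument gives (a) and (b). The elements $\gamma\in Q$ satisfying any of the three hypotheses lie in finitely many double cosets of $H^*$. As $H^*$ is separable, some finite index $Q'\ge H^*$ misses all of them except $H^*$.

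Define a $Q'$-invariant labelling $z'$ as follows. On $\gamma B^+$, use the translate of $z$; this is consistent by (a). Elsewhere, label edges by entering and leaving the sets $\gamma A_j$, for $\gamma\in Q'/H_j'$, as in the definition of $w$. By (c), two of these sets can have boundary edges within $d$ of each other only inside $Q'B$. By (b), the two rules agree on edges of $\gamma B^+$ not contained in $\gamma B$.

A loop reading a relator of $\Gamma$ that meets $\gamma B$ lies in $\gamma B^+$, and so has trivial $z'$-holonomy. One that misses $Q'B$ crosses the boundary of at most one $\gamma A_j$, entering as often as it leaves; its holonomy is trivial too. Thus holonomy along paths from $1$ defines a homomorphism to $R$ from the preimage of $Q'$ in $\Gamma$. The generators of $N_1$ are read by loops in $B^+$, so this homomorphism extends $\sigma$.
\end{proof}

\section{The bootstrap}

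We can now assemble the pieces.

\begin{thm}\label{thm;main}
Every free-by-cyclic group has a wall structure that cuts all nontrivial elements. In particular, it acts freely on a CAT(0) cube complex.
\end{thm}
\begin{proof}
We induct on the rank of $F$. The action on a line through $h$ cuts every element outside $F$, which settles the case $F=1$. Since wall structures can be induced, we may replace $\phi$ by a power whenever convenient.

\smallskip
Suppose first that no proper free factor system carries the polynomial subgroups, and take the graph of groups of \cref{lem;JSJ}. Each vertex group has a wall structure in which the incident edge groups are bounded, and in which the uncut nontrivial elements of $F_v$ are conjugate to powers of finitely many periodic elements. For a triangular vertex, apply \cref{prop;tubes}, marking two generators of nonzero height in each incident edge group. For a hyperbolic vertex, use the theorem of Einstein and Groves \cite{EG}, based on the surfaces of Cooper and Futer \cite{CF}: the group of a finite volume hyperbolic $3$-manifold acts cocompactly on a CAT(0) cube complex, with cusp groups elliptic and all cell stabilisers trivial or parabolic. (In the nonorientable case, induce from the orientation cover.) The parabolic elements of $F_v$ are conjugate to powers of boundary curves.

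By \cref{lem;tree}, $\Gamma$ has a wall structure that cuts all nontrivial elements of $F$, apart from conjugates of powers of finitely many periodic elements. Add one wall structure from \cref{prop;tilt} for each of these, and the one given by $h$.

\smallskip
Otherwise, the smallest free factor system carrying the polynomial subgroups is proper, and it is $\phi$-invariant. Choose a maximal $\phi$-periodic proper free factor system $\calB=(B_1,\dots,B_\ell)$ above it. We may assume that $\phi$ preserves the conjugacy class of each $B_i$. By induction, each suspension $P_i=B_i\rtimes\Z$ has a wall structure cutting all nontrivial elements.

Assume the Kurosh co-rank of $\calB$ is at least $3$. The action in \cref{thm;relative} cuts every element that has no power conjugate into some $P_i$. Two copies of the wall structure on $P_i$ give a homomorphism to the subgroup $R\le\calS(\Omega)$ where $|b|$ is even, with $\Omega$ infinite. The group $R$ is perfect: $\mathrm{Sym}(\Omega)$ is perfect, and every two-element set has the form $x+\pi x$ with $|x|$ even and $\pi$ a transposition. By \cref{thm;extension}, the restriction of this homomorphism to $N_i$ extends to a finite index subgroup of $\Gamma$. The induced wall structure on $\Gamma$ cuts every nontrivial element with a power conjugate into $P_i$. The sum of these finitely many structures cuts everything nontrivial.

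\smallskip
It remains to treat Kurosh co-rank $2$. The empty system in $F_2$ is excluded, since the commutator of a basis is periodic. As in \cite[Sec.~4]{DKM}, after passing to a power and rechoosing $t$, there are two possibilities.

If $F=B_1*B_2$, then $\Gamma=P_1*_{\langle t\rangle}P_2$. Taking multiples of the two wall structures makes the values of $\tau(t)$ agree, and \cref{lem;cyclic} applies.

If $F=B_1*\langle s\rangle$, then $\Gamma$ is the HNN extension of $P_1=B_1\rtimes\langle t\rangle$ with relation $s^{-1}ts=g$, for some $g\in B_1t$. Every polynomially growing class of $F$ is conjugate into $B_1$. This has two consequences.

First, $t$ and $g$ have no conjugate nontrivial powers in $P_1$. For if $t^n=yg^ny^{-1}$ with $y\in P_1$, then $ys^{-1}$ commutes with $t^n$. Multiplying it by a power of $t$ gives a periodic element of $F$ that is not conjugate into $B_1$.

Second, $t$ and $g$ do not both lie in conjugates of suspensions of polynomial subgroups of $B_1$. If they did, there would be nontrivial $x_1,x_2\in B_1$ growing polynomially under conjugation by $t$ and by $g$, respectively. Then $x_1sx_2s^{-1}$ would grow polynomially under conjugation by $t$, and it is not conjugate into $B_1$.

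So the monodromy of $P_1$ grows exponentially, and $P_1$ is hyperbolic relative to the suspensions of its polynomial subgroups. At least one of $t$ and $g$ is loxodromic. Add to the peripheral structure the maximal cyclic subgroups containing the loxodromic ones \cite{OsinElem}. Now $t$ and $g$ lie in nonconjugate peripheral subgroups. By \cref{lem;special}, $P_1$ has a cubulable hyperbolic quotient in which $g$ has finite order and $t$ has infinite order. This gives a wall structure with $\tau(g)=0<\tau(t)$. By symmetry there is one with $\tau(t)=0<\tau(g)$.

The values of $\tau$ are integers by \cref{lem;crossing}. Adding copies of one of these two structures to a positive multiple of the structure given by induction, we achieve $\tau(t)=\tau(g)$. We conclude with \cref{lem;cyclic}.
\end{proof}

\end{document}
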